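\documentclass[10pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thm2}{Theorem}[section]
\newtheorem{lem2}[thm2]{Lemma}
\newtheorem{cor2}[thm2]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{cons}[thm]{Construction}
\newtheorem{disc}[thm]{Discussion}
\newtheorem{cons2}[thm2]{Construction}

\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\omin}{\otimes_{\min}}
\newcommand{\dist}{\operatorname{dist}}
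\newcommand{\girth}{\operatorname{girth}}

\begin{document}

\title{On Local Reflexivity for Minimal Tensor Products of C$^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We will show that the minimal tensor product of two locally reflexive C$^*$-algebras need not be locally reflexive. First we will construct a finitely generated small cancellation group $\Gamma$ whose relators have large finite symmetry groups. It will then be shown that $C^*_r(\Gamma)$ is locally reflexive, whereas the II$_1$ factor of $\Gamma\times\Gamma\times\Gamma$ has no weakly dense, locally reflexive C$^*$-subalgebra at all. Consequently there is a simple, locally reflexive, reduced group C$^*$-algebra whose tensor square is not locally reflexive.
\end{abstract}

\section{Introduction}

Local reflexivity entered the theory of C$^*$-algebras through the work of Archbold and Batty \cite{AB} and of Effros and Haagerup \cite{EH}. It is the companion of exactness, in the sense that the two properties govern the two variables of the sequence
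\[
0\rightarrow \mathfrak{J}\omin\fB\rightarrow\fA\omin\fB\rightarrow(\fA/\mathfrak{J})\omin\fB\rightarrow0 .
\]
This sequence is exact if $\fB$ is exact, and it is also exact if $\fA$ is locally reflexive. Local reflexivity passes to subalgebras, quotients, and unitizations, and Kirchberg proved that exact C$^*$-algebras are locally reflexive (see \cite{Ki2} and Chapter 9 of \cite{BO}).

The following theorem contains the definition and the reformulation that we will use. Throughout, $\odot$ denotes the algebraic tensor product, $\mathcal{M}_n(\mathbb{C})$ the $n\times n$ matrices, and $C^*_r(\Gamma)$ and $L(\Gamma)$ the reduced C$^*$-algebra and the von Neumann algebra of a discrete group $\Gamma$.

\begin{thm2}[Effros, Haagerup; see Section 9.2 of \cite{BO}]
\label{EH}
For a unital C$^*$-algebra $\fA$ the following are equivalent:
\begin{enumerate}
\item The inclusion of each finite dimensional operator system $E\subseteq\fA^{**}$ is a point-weak$^*$ limit of contractive, completely positive maps from $E$ to $\fA$.
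\item For each unital C$^*$-algebra $\fB$, the canonical $^*$-homomorphism $\fA^{**}\odot\fB\to(\fA\omin\fB)^{**}$ is continuous for the minimal tensor norm.
\end{enumerate}
An algebra with these properties is called locally reflexive.
\end{thm2}

Reduced free products behave well in this circle of ideas. Skoufranis \cite{Sk} proved that the free product analog of the above sequence is always exact, and Zhao and Dong \cite{ZD1} proved that reduced free products preserve local reflexivity. Tensor products have been harder to understand. As recorded in \cite{ZD1}, Kirchberg asked whether local reflexivity is preserved even by tensoring with the CAR algebra. That paper answers the question by showing that $\fA\omin\fB$ is locally reflexive whenever $\fA$ is locally reflexive and $\fB$ is exact.

This does not settle the case of two locally reflexive factors. Indeed, Zhao and Dong \cite{ZD2} have since answered the question in Kirchberg's address \cite{Ki1} by constructing a reduced group C$^*$-algebra that is locally reflexive but not exact. Reduced group C$^*$-algebras that are not locally reflexive were first found by Dong and Dong \cite{DD} among wreath products. For uniform Roe algebras, Sako \cite{Sa} had shown that local reflexivity and exactness coincide.

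In this paper we will settle the tensor product problem in the negative. The failure is visible in the von Neumann algebra, so it cannot be repaired by choosing a different weakly dense subalgebra.

\begin{thm2}
\label{main}
There exists a finitely generated group $\Gamma$ with the following properties:
\begin{enumerate}
\item $C^*_r(\Gamma)$ is simple, has a unique tracial state, and is locally reflexive.
\item If $\fA$ is a locally reflexive C$^*$-algebra and $\tau$ is a tracial state on $\fA$ with GNS representation $\pi_\tau$, then $\pi_\tau(\fA)''$ has no von Neumann subalgebra isomorphic to $L(\Gamma\times\Gamma\times\Gamma)$.
\end{enumerate}
In particular, no weakly dense C$^*$-subalgebra of $L(\Gamma\times\Gamma\times\Gamma)$ is locally reflexive.
\end{thm2}

\begin{cor2}
\label{square}
There exists a finitely generated group $\Lambda$ such that $C^*_r(\Lambda)$ is simple and locally reflexive but $C^*_r(\Lambda)\omin C^*_r(\Lambda)$ is not locally reflexive. There also exists a II$_1$ factor $\fM$ that has a weakly dense, locally reflexive C$^*$-subalgebra while $\fM\,\overline{\otimes}\,\fM$ has none.
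\end{cor2}
\begin{proof}
If $C^*_r(\Gamma^2)$ is not locally reflexive, let $\Lambda=\Gamma$. Otherwise let $\Lambda=\Gamma^2$ and apply the second part of Theorem \ref{main} to the inclusion $L(\Gamma^3)\subseteq L(\Gamma^4)$. In the same way, one of $L(\Gamma)$ and $L(\Gamma^2)$ serves as $\fM$.
\end{proof}

Thus the class of groups with locally reflexive reduced C$^*$-algebra is not closed under direct products, and hence not under extensions. The second part of Theorem \ref{main} may be compared with Ozawa's result \cite{Oz} that the von Neumann algebra of a non-exact group has no weakly dense exact C$^*$-subalgebra. Our group is necessarily non-exact, so Theorem \ref{main} also recovers the negative answer to Kirchberg's question given in \cite{ZD2}. We will not use the results of \cite{DD}, \cite{ZD1}, or \cite{ZD2}.

In Section 2 we will construct $\Gamma$ and study its Cayley graph. Each relator is a cover of an expander with $N$ vertices, and its deck group $V$ has order about $N^{2/5}$. At each scale we use three covers, and each cover is included with $|V|$ different random labellings.

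In Section 3 we will prove that $C^*_r(\Gamma)$ is locally reflexive. After an injective summand is removed, every state on $C^*_r(\Gamma)\omin\fB$ is approximated by vectors that are spread evenly over relators. Vectors with small Schmidt coefficients induce functionals that are bounded on $L^2(L(\Gamma))$, which is what we need. Vectors of small Schmidt rank need not do so. However, since $|V|^2$ is much smaller than $N$, they cannot distinguish one random labelling from another, and averaging over the labellings restores the bound.

In Section 4 we will prove the second part of Theorem \ref{main}. In $\Gamma^3$ the three covers combine into one with deck group $V^3$. It is detected by states supported under a projection of trace at most $N/|V|^3$. These traces are summable, and this will be incompatible with local reflexivity.

\section{A Group with Symmetric Relators}

\subsection{Notation and a Construction}

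The purpose of this section is to choose the graphs, then their covers, and finally the labellings. The first two steps are standard probabilistic arguments; compare \cite{Kr} and \cite{ACKM}. Put $d=10^4$ and $\delta_q=10^{-5q^2}$ for $q\in\mathbb{N}$.

\begin{lem}
\label{graphs}
For every sufficiently large $g$ there is a finite, connected, simple graph $X$ with $N\leq10^g$ vertices such that:
\begin{enumerate}
\item $X$ has degrees at most $d$, girth at least $g$, and at least $2N$ edges.
\item Each set $Z$ of at most $N/2$ vertices is joined to its complement by at least $\delta_1|Z|$ edges.
\item For every $q$, each set $Z$ of at most $\delta_qN$ vertices spans at most $(1+1/q)|Z|$ edges.
\end{enumerate}
\end{lem}
\begin{proof}
Take $M=10^g$ vertices and join each pair independently with probability $8/M$. For $z\leq\delta_qM$, the probability that some $z$ vertices span more than $(1+1/q)z$ edges is at most
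\[
\left(\frac{eM}{z}\right)^z\left(\frac{4ez}{M}\right)^{(1+1/q)z}\leq\left(400\cdot10^{-5q}\right)^z .
\]
The sum of these bounds over all $z,q\geq1$ is less than $1/100$. With probability tending to one there are at least $3.5M$ edges. The expected number of cycles of length less than $g$ is at most $8^g=o(M)$. The expected number of edges meeting a vertex of degree greater than $d$ is at most $d^{-1}\mathbb{E}\sum_x\deg(x)^2\leq72M/d$. Delete all such edges and one edge from each short cycle. By Markov's inequality, some outcome retains more than $3M$ edges and satisfies (3) with $M$ in place of $N$.

Let $e(U)$ be the number of edges spanned by $U$. Choose a non-empty set $U$ maximizing $e(U)/|U|-|U|/M$, let $a>2$ be the maximum, and let $X$ be the graph induced on $U$. Then $e(U)>2|U|$, so $N=|U|>\delta_1M$. If $U=Z\sqcup Z'$, the number of edges between $Z$ and $Z'$ is at least
\[
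|U|\left(a+\frac{|U|}{M}\right)-|Z|\left(a+\frac{|Z|}{M}\right)-|Z'|\left(a+\frac{|Z'|}{M}\right)=\frac{2|Z||Z'|}{M}.
\]
This proves (2) and connectedness.
\end{proof}

For a function $\sigma:E(X)\to\{\pm1\}$ on the edges, let $\Delta_\sigma$ be the positive matrix determined by
\[
\langle\Delta_\sigma f,f\rangle=\sum_{xy\in E(X)}|f(x)-\sigma(xy)f(y)|^2 .
\]
By (2) and Cheeger's inequality, the ordinary Laplacian $\Delta_1$ is bounded below on the orthogonal complement of the constants by some $\lambda_0>0$ independent of $X$. Property (2) also bounds the diameter of $X$ by a constant multiple of $\log N$, and hence of the girth.

\begin{lem}
\label{signs}
There is an $\epsilon_0\in(0,\lambda_0]$ with the following property. Let $X$ be as in Lemma \ref{graphs} with $N$ sufficiently large, and let $V$ be a power of $\mathbb{Z}/2\mathbb{Z}$ with $N^{2/5}\leq|V|<2N^{2/5}$. Then there is a map $c=(c_1,c_2,c_3):E(X)\to V^3$ such that $\Delta_{\chi\circ c}\geq\epsilon_0$ for every non-trivial character $\chi$ of $V^3$.
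\end{lem}
\begin{proof}
Choose $\epsilon_0\leq\lambda_0$ so that $2\epsilon_0+8d\epsilon_0/\lambda_0\leq2/5$. Suppose $\langle\Delta_\sigma f,f\rangle<\epsilon_0$ for a real unit vector $f$, and write $f=\theta|f|$ where $\theta$ takes the values $\pm1$. Then $\langle\Delta_1|f|,|f|\rangle<\epsilon_0$, so $\|f-N^{-1/2}\theta\|^2\leq2\epsilon_0/\lambda_0$. Since $\|\Delta_\sigma\|\leq2d$, we obtain $\langle\Delta_\sigma\theta,\theta\rangle\leq2N/5$. Thus $\sigma(xy)\neq\theta(x)\theta(y)$ for at most $N/10$ edges.

If $\sigma$ is uniformly random and $\theta$ is fixed, the number $F$ of such edges satisfies $\mathbb{E}\,5^{-F}\leq(3/5)^{2N}$. Hence the probability that $\Delta_\sigma\geq\epsilon_0$ fails is at most $2^N5^{N/10}(3/5)^{2N}\leq(9/10)^N$. Now choose $c$ uniformly at random. For each non-trivial $\chi$ the function $\chi\circ c$ is uniformly random, and there are fewer than $8N^{6/5}$ characters.
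\end{proof}

A labelling of a graph by a set $S$ assigns an orientation and an element of $S$ to every edge, so each path is labelled by a word in $S\sqcup S^{-1}$. A path is reduced if it does not backtrack. A labelling is reduced if all reduced paths have freely reduced labels.

\begin{thm}[Osajda \cite{Os}]
\label{osajda}
Let $(X_n)_{n\geq1}$ be finite, connected graphs of uniformly bounded degree whose girths tend to infinity and whose diameters are at most a constant multiple of their girths. Let $0<\lambda\leq1/6$. After passing to a subsequence, there is a reduced labelling of $\bigsqcup_nX_n$ by a finite set such that the label of a reduced path of length at least $\lambda\girth(X_n)$ in $X_n$ is the label of no other path in the disjoint union.
\end{thm}

\begin{nota}
\label{forms}
Fix graphs $X_n$ from Lemma \ref{graphs} with a labelling by a finite set $S_0$ as in Theorem \ref{osajda} for $\lambda=1/2000$. Let $N_n$ be the number of vertices of $X_n$, let $V_n$ and $c=(c_1,c_2,c_3)$ be given by Lemma \ref{signs}, and put
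\[
\ell_n=\lfloor\girth(X_n)/1000\rfloor,\qquad D_n=\lfloor N_n^{9/20}\rfloor,\qquad k=10^{6001}.
\]
We may assume that $\ell_n\geq1$. Then $N_n\leq10^{2000\ell_n}$, and a reduced path of length at least $\ell_n$ in $X_n$ is determined by its label.

For $i\in\{1,2,3\}$ let $Y_{n,i}$ be the cover of $X_n$ with vertex set $X_n\times V_n$ in which $(x,v)$ is joined to $(y,v+c_i(xy))$ for each edge $xy$. Summing $c$ along closed paths maps the fundamental group of $X_n$ onto $V_n^3$, since otherwise $\Delta_{\chi\circ c}$ would have a kernel for some non-trivial $\chi$. In particular $Y_{n,i}$ is connected.

Let $S=(S_0\times\{1,\ldots,k\})\sqcup\{s_*\}$. A map $L:E(X_n)\to\{1,\ldots,k\}$ refines the labelling of $X_n$ to a reduced labelling by $S$, which we lift to $Y_{n,i}$. The letter $s_*$ is never used. For a reduced word $w$, let $\varphi_L(w)$ be the proportion of vertices of $X_n$ at which a path labelled $w$ begins.

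A function $\xi$ from the vertices of $Y_{n,i}$ to a Hilbert space will be called \emph{$C$-flat} if
\[
\sum_y\|\xi(y)\|^2\leq1\qquad\mbox{and}\qquad\sum_{v\in V_n}\|\xi(x,v)\|^2\leq\frac{C}{N_n}\quad\mbox{for all }x\in X_n .
\]
Given a family $b=(b_w)$ of contractions in $\mathcal{M}_{D_n}(\mathbb{C})$ indexed by the reduced words of length at most $r$, define
\[
\Phi_i(L,C,b)=\max_\xi\ \operatorname{Re}\sum_w\sum_y\langle b_w\xi(yw),\xi(y)\rangle .
\]
The maximum is over all $C$-flat $\xi:Y_{n,i}\to\mathbb{C}^{D_n}$. The inner sum is over the vertices $y$ at which a path labelled $w$ begins, and $yw$ denotes the end of that path.
\end{nota}

The last part of the next lemma says that coefficients of size $D_n$ cannot tell the labellings apart.

\begin{lem}
\label{labels}
Let $r\in\mathbb{N}$. For all sufficiently large $n$ there are maps $L_{i,j}:E(X_n)\to\{1,\ldots,k\}$, where $1\leq i\leq3$ and $1\leq j\leq|V_n|$, such that:
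\begin{enumerate}
\item No two of them agree on all edges of a reduced path of length $\ell_n$.
\item $\sum_{|w|<\ell_n}\varphi_{L_{i,j}}(w)^2\leq6$ for all $i$ and $j$, where the sum is over reduced words.
\item $|\Phi_i(L_{i,j},C,b)-\Phi_i(L_{i,j'},C,b)|\leq1/r$ for all $i,j,j'$, all $C\in\{1,\ldots,r\}$, and all families $b$ of contractions indexed by the reduced words of length at most $r$.
\end{enumerate}
\end{lem}
\begin{proof}
We suppress $n$ and choose the maps one at a time. Let $L$ be uniformly random. A reduced path of length at most $\ell$ has distinct edges and is determined by its endpoints, so there are at most $N^2$ such paths. Hence the probability that $L$ violates (1) with a previously chosen map is at most $3|V|N^2k^{-\ell}\leq N^3k^{-\ell}\leq10^{-\ell}$.

The quantity $N^2\sum_{|w|<\ell}\varphi_L(w)^2$ counts ordered pairs of reduced paths of length less than $\ell$ with equal labels. Pairs of length zero contribute $N^2$, and pairs of equal paths contribute at most $N^2$. Consider two distinct paths of length $l\geq1$ with the same $S_0$-label. Since that labelling is reduced, their edges in corresponding positions are distinct. Equality of their $S$-labels thus requires $L$ to be constant on each class of a partition of at least $l$ edges into classes of size at least two. This has probability at most $k^{-l/2}$. Therefore
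\[
\mathbb{E}\sum_{|w|<\ell}\varphi_L(w)^2\leq2+\sum_{l\geq1}d^{2l}k^{-l/2}\leq3,
\]
so (2) fails with probability at most $1/2$.

For (3), group the terms defining $\Phi_i(L,C,b)$ according to the path in $X$ that they cover. The lifts of one path give a bijection between two fibres, so by flatness they contribute at most $C/N$ in absolute value. Only $O_r(1)$ paths of length at most $r$ use a given edge. Hence changing $L$ on one edge changes $\Phi_i(L,C,b)$ by $O_r(1/N)$.

McDiarmid's inequality \cite{Mc} states that a function of $M$ independent variables, each of which can change it by at most $a$, deviates from its mean by $t$ or more with probability at most $2\exp(-2t^2/(Ma^2))$. Thus for fixed $i$, $C$, and $b$,
\[
\mathbb{P}\left(|\Phi_i(L,C,b)-\mathbb{E}\Phi_i(L,C,b)|\geq\frac{1}{4r}\right)\leq2e^{-a_rN}
\]
where $a_r>0$ depends only on $r$. Each $y\mapsto yw$ is a partial bijection, so
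\[
|\Phi_i(L,C,b)-\Phi_i(L,C,b')|\leq\sum_w\|b_w-b'_w\|.
\]
The families $b$ form the unit ball of a normed space of dimension $O_r(D^2)$. They therefore admit a net of $\exp(O_r(N^{9/10}))$ points that is $1/(8r)$-dense for the distance on the right. By a union bound, with probability tending to one, $\Phi_i(L,C,b)$ is within $1/(2r)$ of its mean for all $i$, $C$, and $b$ simultaneously. For large $n$ some $L$ meets all three requirements.
\end{proof}

\begin{cons}
\label{group}
Put
\[
M_n=(2|S|+1)^{2N_n^2}\qquad\mbox{and}\qquad t_n=16nM_n .
\]
By passing recursively to a subsequence and renumbering, we may assume that $N_n$ and $\ell_n$ are increasing, that $|V_n|\leq N_n$, that Lemma \ref{labels} holds for $X_n$ with $r=n$, and that
\[
\ell_{n+1}\geq20t_n\qquad\mbox{and}\qquad\sum_{n\geq1}N_n^{-1/5}<1 .
\]
Let $Y_{n,i,j}$ be $Y_{n,i}$ with the labelling given by $L_{i,j}$, and let $Y$ be the disjoint union of these labelled graphs. Define
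\[
\Gamma=\langle\,S\mid\mbox{labels of closed paths in }Y\,\rangle .
\]
Theorem \ref{osajda} and Lemma \ref{labels}(1) give the following property.
\begin{itemize}
\item[$(*)$] If a reduced path of length at least $\ell_n$ in $Y_{n,i,j}$ has the same label as a second path in $Y$, then the second path also lies in $Y_{n,i,j}$, and the two differ by a deck transformation.
\end{itemize}
\end{cons}

\subsection{Structure of the Cayley Graph}

In this section we will show that the outer parts of distinct relators are far apart. The Cayley graph of $\Gamma$ has an edge from $h$ to $hs$ for each $s\in S$. We write $\dist$ for its metric, $|h|=\dist(1,h)$, and $\cN_r(\Omega)$ for the closed $r$-neighbourhood of a set $\Omega$.

A piece is a labelled path having two lifts to $Y$ that are not related by a label-preserving automorphism. By $(*)$, pieces in $Y_{n,i,j}$ have length less than $\ell_n$, while cycles have length at least $1000\ell_n$. Thus $Y$ satisfies the graphical $Gr'(1/1000)$ condition, and the following applies.

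\begin{thm}[see Lemmas 2.4 and 2.15 of \cite{GS}]
\label{GS}
Every label-preserving map from a component of $Y$ to the Cayley graph is an isometric embedding with convex image. Every closed path in the Cayley graph bounds a van Kampen diagram whose faces are labelled by simple closed paths in $Y$ and whose interior arcs are pieces.
\end{thm}

\begin{disc}
\label{relators}
The image $R$ of a label-preserving map from $Y_{n,i,j}$ to the Cayley graph will be called a \emph{relator} of type $(n,i,j)$ and index $n(R)=n$. We write $\ell_R=\ell_n$. By convexity, a geodesic between two common vertices of relators $R$ and $R'$ lies in both. It then follows from $(*)$ that
\[
\operatorname{diam}(R\cap R')<\min\{\ell_R,\ell_{R'}\}\qquad\mbox{whenever }R\neq R' .
\]
For the same reason, $R$ determines its type and the covering map $p_R:R\to X_n$. Note that $R$ has diameter at most $N_n^2<t_n<\ell_{n+1}$.

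The unused letter $s_*$ splits $\Gamma$ as the free product of an infinite group and $\mathbb{Z}$. Hence $C^*_r(\Gamma)$ is simple with a unique tracial state by \cite{PS}, and $L(\Gamma)$ is a II$_1$ factor.
\end{disc}

\begin{lem}
\label{triangle}
Let $e$ be an edge that lies on exactly one side of a geodesic triangle. Then $e$ lies on a simple cycle $\kappa$ in a relator $R$ such that at most $9\ell_R$ edges of $\kappa$ are off the triangle. Moreover, any two sides of the triangle together contain at least $491\ell_R$ edges of $\kappa$.
\end{lem}
\begin{proof}
Extend $e$ in both directions along its side until it first meets the other two sides. Join the endpoints of the resulting segment by a simple path made of at most one segment from each of those sides. This gives a simple closed path through $e$ consisting of at most three geodesics. The diagram provided by Theorem \ref{GS} is therefore a disc. The boundary of each face maps to a simple cycle in a relator. Let $\kappa$ be the cycle of the face containing $e$. If there is only one face, then $\kappa$ lies on the triangle.

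Otherwise erase all vertices of degree two, and let $a(\Pi)$ and $i(\Pi)$ be the numbers of exterior and interior arcs of a face $\Pi$. Since all remaining vertices have degree at least three, Euler's formula gives Strebel's inequality (compare Lemma 2.14 of \cite{GS})
\[
\sum_\Pi\bigl(6-2a(\Pi)-i(\Pi)\bigr)\geq6 .
\]
At most three faces have a corner of the closed path in the interior of an exterior arc, and each of these contributes at most $3$. Every other face contributes at most $0$. Indeed, if $a(\Pi)\geq2$ then $i(\Pi)\geq2$. If $a(\Pi)\leq1$, then the exterior part is geodesic and so is at most half of the boundary, which forces $i(\Pi)\geq500$. It follows that every term is at least $-3$. Hence $i(\Pi)\leq9$ for all $\Pi$, which proves the first claim.

A geodesic contains at most half of the edges of $\kappa$, and $\kappa$ has at least $1000\ell_R$ edges. This proves the second claim.
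\end{proof}

\begin{nota}
Fix a spanning tree of the Cayley graph in which the path $\gamma_h$ from each $h$ to $1$ is a geodesic. For a relator $R$, let $R^+$ be the set of $h$ such that $|h|\geq100\ell_R$ and the first $100\ell_R$ edges of $\gamma_h$ lie in $R$. Put
\[
W_n=\bigcup_{n(R)>n}R^+ .
\]
When $h$ is fixed, the \emph{depth} of a vertex $v$ is $|h|-|v|$. An edge has depth $j$ if it joins vertices of depths $j-1$ and $j$.
\end{nota}

\begin{lem}
\label{separate}
If $R\neq R'$ then $\dist(R^+,(R')^+)>\min\{\ell_R,\ell_{R'}\}$.
\end{lem}
\begin{proof}
Let $\ell=\ell_R\leq\ell_{R'}$. Suppose $h\in R^+$ and $h'\in(R')^+$ are joined by a geodesic $\beta$ of length at most $\ell$, and measure depth from $h$. For $\ell<j\leq99\ell$, the paths $\gamma_h$ and $\gamma_{h'}$ have unique edges $e_j$ and $e'_j$ of depth $j$, which lie in $R$ and $R'$ respectively. The path $\beta$ has no edge of that depth. By Discussion \ref{relators} there is a $j$ with $30\ell<j\leq31\ell$ and $e_j\neq e'_j$. Apply Lemma \ref{triangle} to $e_j$ to obtain a cycle $\kappa$ in a relator $R''$, and let $\ell''=\ell_{R''}$.

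If $\ell''<\ell$, then $R''$ has diameter less than $\ell$ and so misses $\beta$. If $\ell''\geq\ell$, then $\beta$ has at most $\ell''$ edges. In both cases $\gamma_h$ contains at least $490\ell''$ edges of $\kappa$. By convexity, $\gamma_h\cap R''$ contains a segment of length $\min\{\ell,\ell''\}$ through $e_j$. This segment also lies in $R$, so $R''=R$.

Now $\kappa$ passes through depth $j\leq31\ell$ and reaches depth at least $490\ell$. Hence it has at least two edges of depth $i$ whenever $31\ell<i\leq99\ell$. One of them is not $e_i$, so it is either $e'_i$ or off the triangle. The latter occurs for at most $9\ell$ values of $i$. Thus at least $59\ell$ edges of the geodesic $\gamma_{h'}$ lie in $R\cap R'$, which contradicts Discussion \ref{relators}.
\end{proof}

\subsection{Tame Subsets}

We will now locate the parts of $\Gamma$ that satisfy an approximate form of Yu's property A.

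\begin{defn}
Let $r\in\mathbb{N}$. A set $\Omega\subseteq\Gamma$ is \emph{$r$-tame} if there are probability measures $\mu_h$ on $\Gamma$, for $h\in\cN_r(\Omega)$, such that $\mu_h$ is supported within a distance of $h$ that does not depend on $h$, and $\|\mu_h-\mu_{h'}\|_1\leq1/r$ whenever $h,h'\in\cN_r(\Omega)$ are adjacent.
\end{defn}

\begin{lem}
\label{tamefar}
If $n<m$ then $\Gamma\setminus\cN_{5t_n}(W_m)$ is covered by three $n$-tame sets.
\end{lem}
\begin{proof}
Let $t=t_n$. The finite set $\cN_{5t}(\{1\})$ is $n$-tame, as we may use a constant measure. By Lemma \ref{separate}, the sets $\cN_{5t+n}(R^+)$ with $n<n(R)\leq m$ are at distance greater than one from each other. Their diameters are uniformly bounded. Using one point mass on each shows that $\cN_{5t}(W_n\setminus W_m)$ is $n$-tame.

Call $h$ remote if $\dist(h,W_n\cup\{1\})>4t$. It remains to construct the measures for remote $h$, since the $n$-neighbourhood of $\Gamma\setminus\cN_{5t}(W_n\cup\{1\})$ consists of remote points.

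Suppose $h$ is remote, $\beta$ is a geodesic of length at most $t$ from $h$ to $h'$, and $2t<j\leq4t$. We claim that the vertices $v\in\gamma_h$ and $v'\in\gamma_{h'}$ of depth $j$ satisfy $\dist(v,v')\leq2N_n^2$. If $v\neq v'$, apply Lemma \ref{triangle} to the edge of depth $j$ on $\gamma_h$ to obtain $\kappa\subseteq R$. If $n(R)>n$, then $t\leq\ell_R$, so $\gamma_h\cap R$ is a segment of length at least $490\ell_R$. Its first vertex lies in $R^+$ and is within $4t$ of $h$, which is impossible. Thus $n(R)\leq n$, and $\kappa$ has diameter at most $N_n^2<t$. It misses $\beta$, so it meets $\gamma_{h'}$ at a vertex within $N_n^2$ of $v$. Comparing depths shows that this vertex is also within $N_n^2$ of $v'$, proving the claim.

We now average along geodesics, as is usual for hyperbolic groups (see Section 5.3 of \cite{BO}). For $v\in\Gamma$ let $H_v=\{h'\mid v\in\gamma_{h'}\}$, and define
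\[
f_h(v)=\Bigl(t-\bigl||h|-|v|-3t\bigr|\Bigr)_+\,\bigl(t-\dist(h,H_v)\bigr)_+ .
\]
For remote $h$, the claim shows that $f_h$ is supported on at most $2tM_n$ points, all within $6t$ of $h$. The vertices of $\gamma_h$ alone give $\|f_h\|_1\geq t^3$. If $h$ and $h'$ are remote and adjacent, then $|f_h-f_{h'}|\leq2t$ pointwise, so $\|f_h-f_{h'}\|_1\leq8t^2M_n$. Therefore $\mu_h=f_h/\|f_h\|_1$ satisfies $\|\mu_h-\mu_{h'}\|_1\leq16M_n/t=1/n$.
\end{proof}

\begin{lem}
\label{tamesparse}
For each $r\in\mathbb{N}$ there is a $\delta>0$ such that, for any choice of sets $Z_R\subseteq X_{n(R)}$ with $|Z_R|\leq\delta N_{n(R)}$, the set
\[
\Omega=\bigcup_{n(R)>r}\left(R^+\cap p_R^{-1}(Z_R)\right)
\]
is $r$-tame.
\end{lem}
\begin{proof}
Let $q=4r(2r+1)$ and $\delta=\delta_q(d+1)^{-(2r+1)}$. Fix $R$, and let $Z$ be the $(2r+1)$-neighbourhood of $Z_R$ in $X_{n(R)}$. By Lemma \ref{graphs}(3), every set $F$ of edges inside $Z$ has at least $q|F|/(q+1)$ endpoints. Take $q$ copies of each edge inside $Z$. By Hall's theorem we can assign every copy to one of its endpoints so that no vertex receives more than $q+1$ copies. By K\"onig's edge colouring theorem for bipartite multigraphs, the copies can be given $q+1$ colours so that copies of one edge have distinct colours, as do copies assigned to one vertex.

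For each colour $a$ define a map $f_a$ of $p_R^{-1}(Z)$ into itself as follows. If a copy of colour $a$ is assigned to $p_R(y)$, move $y$ along the lift of that edge. Otherwise fix $y$. Put
\[
\nu_y=\frac{1}{q(q+1)}\sum_{a=1}^{q+1}\sum_{j=0}^{q-1}1_{\{f_a^j(y)\}} .
\]
If $y,y'\in p_R^{-1}(Z)$ are adjacent, then for $q$ of the colours either $f_a(y)=y'$ or $f_a(y')=y$. Hence $\|\nu_y-\nu_{y'}\|_1\leq4/q$.

For $h\in\cN_r(\Omega)$ choose a nearest point $y\in\Omega$ and let $\mu_h=\nu_y$, computed in the unique relator $R$ with $y\in R^+$. This measure is supported within $r+q$ of $h$. For adjacent $h$ and $h'$ the chosen points are within $2r+1\leq\ell_{r+1}$ of each other, so they lie in the same $R^+$ by Lemma \ref{separate}. By convexity a geodesic between them lies in $p_R^{-1}(Z)$. Thus $\|\mu_h-\mu_{h'}\|_1\leq4(2r+1)/q=1/r$.
\end{proof}

\section{Local Reflexivity of the Reduced C$^*$-Algebra}

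\subsection{An Injective Summand}

We begin by restating local reflexivity in terms of individual functionals.

\begin{disc}
\label{extendible}
Let $\fA$ and $\fB$ be unital C$^*$-algebras. A positive functional $\omega$ on $\fA\omin\fB$ has a unique extension $\widetilde\omega$ to $\fA^{**}\odot\fB$ that is normal in the first variable, and $\widetilde\omega$ is positive. We call $\omega$ \emph{extendible} if $\widetilde\omega$ is continuous for the minimal norm, in which case $|\widetilde\omega(T)|\leq\omega(1)\|T\|_{\min}$. Norm limits of extendible functionals are extendible. By Theorem \ref{EH}, $\fA$ is locally reflexive if and only if, for every $\fB$, all states on $\fA\omin\fB$ are extendible.

Given a unital representation of $\fA\omin\fB$, let $\Pi$ be its extension to $\fA^{**}\odot\fB$ that is normal in the first variable. Call a vector extendible if its vector functional is. By the GNS construction, this holds exactly when $\Pi$ is contractive for the minimal norm on the reducing subspace generated by the vector. Hence the extendible vectors form the closed, invariant subspace
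\[
\bigcap_{T\in\fA^{**}\odot\fB}\operatorname{ran}1_{[0,\|T\|_{\min}^2]}\bigl(\Pi(T^*T)\bigr).
\]
\end{disc}

\begin{nota}
For the rest of Section 3 we use the regular representation $(u_g\zeta)(h)=\zeta(hg)$ on $\ell_2(\Gamma)$. Let $\fA\simeq C^*_r(\Gamma)$ and $\fM\simeq L(\Gamma)$ be the C$^*$-algebra and the von Neumann algebra that it generates. Let $\fD$ be the uniform Roe algebra, which is generated by $\fA$ and $\ell_\infty(\Gamma)$.
\end{nota}

The next lemma is a version of the familiar argument that amenable actions have injective von Neumann algebras.

\begin{lem}
\label{injective}
Let $\pi:\fD\to\mathcal{B}(\cH)$ be a unital representation, let $P$ be the largest central projection of $\pi(\fD)'$ such that $P\pi(\fD)'$ is injective, and let $E=\inf_m\pi(1_{W_m})$.
\begin{enumerate}
\item For each $\xi\in(1-P)\cH$, the numbers $\alpha_\xi(r)=\sup\{\|\pi(1_\Omega)\xi\|^2\mid\Omega\mbox{ is $r$-tame}\}$ tend to zero.
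\item The subspaces $\pi(u_g)E(1-P)\cH$, for $g\in\Gamma$, have dense span in $(1-P)\cH$.
\end{enumerate}
\end{lem}
\begin{proof}
For each $r$ let $\Omega_r$ be an $r$-tame set, with measures $\mu_h$. Put $a_h=(1-\dist(h,\Omega_r)/r)_+\,\mu_h$, which is zero outside $\cN_r(\Omega_r)$. Then $\|a_h-a_{hs}\|_1\leq2/r$ for all $h\in\Gamma$ and $s\in S$. The functions $a^g(h)=a_h(hg)$ vanish for all but finitely many $g$. On the type I algebra $\fP=\pi(\ell_\infty(\Gamma))'$ define
\[
\Psi_r(T)=\sum_g\pi(a^g)\,\pi(u_g)T\pi(u_g)^* .
\]
The coefficients $\pi(a^g)$ are central in $\fP$. Hence $\Psi_r$ is a contractive, completely positive $\pi(\fD)'$-bimodule map of $\fP$ into itself, and $\Psi_r(1)\geq\pi(1_{\Omega_r})$. Conjugation by $\pi(u_s)$ replaces the coefficient $a^g$ with $h\mapsto a_{hs}(hg)$. Therefore
\[
\|\pi(u_s)\Psi_r(T)\pi(u_s)^*-\Psi_r(T)\|\leq2\|T\|/r .
\]

Any point-weak$^*$ cluster point $\Psi$ is thus a completely positive bimodule map into $\pi(\fD)'$, and $\Psi(1)$ is central in $\pi(\fD)'$. If $Q=1_{[\epsilon,1]}(\Psi(1))$ with $\epsilon>0$, then $T\mapsto(Q\Psi(1))^{-1}\Psi(T)$ is a conditional expectation from the injective algebra $Q\fP Q$ onto $Q\pi(\fD)'$. So $Q\leq P$, and consequently $\Psi(1)\xi=0$. Since this holds for every cluster point, $\|\pi(1_{\Omega_r})\xi\|\to0$. This proves (1).

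Suppose $\xi\in(1-P)\cH$ is orthogonal to the subspaces in (2). As $P$ commutes with $E$ and $\pi(u_g)$, we have
\[
\lim_m\pi(1_{W_mg^{-1}})\xi=\pi(u_g)E\pi(u_g)^*\xi=0
\]
for every $g$. Hence $\pi(1_{\cN_{5t_n}(W_m)})\xi\to0$ as $m\to\infty$ for each fixed $n$. Lemma \ref{tamefar} gives $\|\xi\|^2\leq3\alpha_\xi(n)$, so $\xi=0$ by (1).
\end{proof}

\subsection{Vectors on a Single Relator}

This section contains the main step of the proof. Fix a unital C$^*$-algebra $\fB$, represented faithfully and with infinite multiplicity on a Hilbert space $\cK$.

\begin{disc}
\label{SK}
For $K>0$ let $\cS_K$ be the set of positive functionals $\omega$ on $\fM\omin\fB$ such that
\[
|\omega(A\otimes1)|\leq K\|A\|_2\qquad\mbox{for all }A\in\fM ,
\]
where $\|\cdot\|_2$ is the $2$-norm of the trace. This set is convex, is weak$^*$ compact, and contains $0$.

If $\omega\in\cS_K$ and $B\geq0$, then $\omega(\,\cdot\otimes B)$ is dominated by a multiple of the normal functional $\omega(\,\cdot\otimes1)$, and so is normal. Composing $\omega$ with the normal surjection $\fA^{**}\to\fM$ in the first variable shows that the restriction of $\omega$ to $\fA\omin\fB$ is extendible.
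\end{disc}

We regard vectors in $\ell_2(\Gamma)\otimes\cK$ as $\cK$-valued functions, so it makes sense for a vector supported on a relator to be $C$-flat. For such a vector write $\psi_\xi(g)=\langle(u_g\otimes1)\xi,\xi\rangle$. A finite sum of vector functionals of this kind lies in $\cS_K$ as soon as the corresponding sum of the functions $\psi_\xi$ has norm at most $K$ in $\ell_2(\Gamma)$.

\begin{lem}
\label{marginal}
Let $\xi$ be a $C$-flat vector on a relator $R$ of type $(n,i,j)$, with largest Schmidt coefficient $s$. Then
\[
\sum_{|g|<\ell_n}|\psi_\xi(g)|^2\leq6C^2\qquad\mbox{and}\qquad\sum_{|g|\geq\ell_n}|\psi_\xi(g)|^2\leq|V_n|s^2 .
\]
If $\xi'$ is supported on a relator of type $(n,i,j')$ with $j'\neq j$, then $\psi_\xi(g)\psi_{\xi'}(g)=0$ whenever $|g|\geq\ell_n$.
\end{lem}
\begin{proof}
Fix a geodesic word $w_g$ for each $g$. By convexity, $y$ and $yg$ both lie in $R$ exactly when $w_g$ labels a path in $R$ beginning at $y$. The number $\psi_\xi(g)$ is the sum of $\langle\xi(yg),\xi(y)\rangle$ over these $y$. Summing over each fibre and using flatness gives $|\psi_\xi(g)|\leq C\varphi_{L_{i,j}}(w_g)$. The first inequality follows from Lemma \ref{labels}(2).

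If $|g|\geq\ell_n$, then by $(*)$ these $y$ lie in a single fibre, so there are at most $|V_n|$ of them. Writing $s_a$ for the Schmidt coefficients of $\xi$, we obtain
\[
\sum_{|g|\geq\ell_n}|\psi_\xi(g)|^2\leq|V_n|\sum_{y,y'\in R}|\langle\xi(y'),\xi(y)\rangle|^2=|V_n|\sum_as_a^4\leq|V_n|s^2 .
\]
The last statement also follows from $(*)$.
\end{proof}

\begin{prop}
\label{simulate}
Let $C\in\mathbb{N}$, let $\epsilon>0$, and let $T=\sum_gu_g\otimes B_g$ be a self-adjoint finite sum with $B_g\in\fB$. If $n$ is sufficiently large, then every $C$-flat vector $\xi$ on a relator of index $n$ satisfies
\[
\langle T\xi,\xi\rangle\leq\max_{\omega\in\cS_{6C}}\omega(T)+\epsilon .
\]
\end{prop}
\begin{proof}
By scaling we may assume that $\sum_g\|B_g\|\leq1$. Choose $J\in\mathbb{N}$ with $2J^{-1/2}<\epsilon/2$ and put $\eta=1/(20J)$. Let the relator have type $(n,i,j)$, and write $N=N_n$ and $V=V_n$.

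Consider the numbers $\theta_a=N^{-2/5-a\eta}$ for $0\leq a\leq J$. There is an $a<J$ such that the squared Schmidt coefficients of $\xi$ lying in $(\theta_{a+1},\theta_a]$ have sum at most $1/J$. Split the Schmidt decomposition as
\[
\xi=\xi_1+\xi_2+\xi_3
\]
according as the squared coefficient is above, in, or below this interval. Each summand is obtained from $\xi$ by applying a projection on $\cK$, and so is $C$-flat. The Schmidt coefficients of $\xi_1$ have sum at most $\theta_a^{-1/2}$, and those of $\xi_3$ are each at most $\theta_{a+1}^{1/2}$. Thus
\[
|\langle(u_g\otimes B_g)\xi_1,\xi_3\rangle|\leq\|B_g\|N^{-\eta/2}.
\]
Since $\|\xi_2\|\leq J^{-1/2}$, it follows that
\begin{equation}
\label{split}
\langle T\xi,\xi\rangle\leq\langle T\xi_1,\xi_1\rangle+\langle T\xi_3,\xi_3\rangle+2J^{-1/2}+2N^{-\eta/2}.
\end{equation}

By Lemma \ref{marginal}, $\|\psi_{\xi_3}\|_2^2\leq6C^2+|V|N^{-2/5}\leq9C^2$. Hence the vector functional $\omega_3$ of $\xi_3$ lies in $\cS_{3C}$.

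The Schmidt rank of $\xi_1$ is at most $\theta_a^{-1}\leq N^{9/20}$, so $\xi_1$ takes values in a subspace $\cK_0\subseteq\cK$ of dimension $D_n$. Take $n$ so large that $n\geq C$ and $B_g=0$ for $|g|>n$. With the geodesic words $w_g$ from the previous proof, let $b_{w_g}$ be the compression of $B_g$ to $\cK_0$, and let $b_w=0$ for all other words. By convexity, for $\cK_0$-valued vectors on any relator of index $n$, the quadratic form of $T$ is the form in Notation \ref{forms}. Thus $\langle T\xi_1,\xi_1\rangle\leq\Phi_i(L_{i,j},C,b)$.

By Lemma \ref{labels}(3), for every $j'\in\{1,\ldots,|V|\}$ there is a $C$-flat vector $\zeta_{j'}$ on a relator of type $(n,i,j')$ with
\[
\langle T\zeta_{j'},\zeta_{j'}\rangle\geq\langle T\xi_1,\xi_1\rangle-1/n .
\]
Let $\omega_1$ be the average of the vector functionals of the $\zeta_{j'}$. The functions $\psi_{\zeta_{j'}}$ have disjoint supports on $\{|g|\geq\ell_n\}$. Therefore Lemma \ref{marginal} gives
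\[
\Bigl\|\frac{1}{|V|}\sum_{j'}\psi_{\zeta_{j'}}\Bigr\|_2^2\leq6C^2+\frac{1}{|V|^2}\sum_{j'}|V|\leq9C^2 .
\]
So $\omega_1\in\cS_{3C}$ and $\omega_1+\omega_3\in\cS_{6C}$. By (\ref{split}),
\[
\langle T\xi,\xi\rangle\leq(\omega_1+\omega_3)(T)+\epsilon/2+2N^{-\eta/2}+1/n ,
\]
and the last two terms tend to zero independently of $\xi$.
\end{proof}

\subsection{Proof of the First Part of Theorem \ref{main}}

It remains to approximate the states left over by Lemma \ref{injective} with flat vectors. We identify $f\in\ell_\infty(\Gamma)$ with $f\otimes1$.

\begin{lem}
\label{flatten}
Let $\omega$ be a state on $\fD\omin\fB$ such that $\omega(1_{W_m})=1$ for all $m$ and
\[
\lim_{r\to\infty}\sup\{\omega(1_\Omega)\mid\Omega\mbox{ is $r$-tame}\}=0 .
\]
Then the restriction of $\omega$ to $\fA\omin\fB$ is extendible.
\end{lem}
\begin{proof}
Fix $\epsilon\in(0,1)$. Choose $r$ so that $\omega(1_\Omega)\leq\epsilon$ for all $r$-tame $\Omega$, let $\delta$ be given by Lemma \ref{tamesparse}, and fix an integer $C\geq1/(\epsilon\delta)$.

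Let $\mathcal{F}$ be the set of functions on $\Gamma$ that vanish off $W_r$ and that, on each $R^+\subseteq W_r$, have the form $f_R\circ p_R$ for some $f_R:X_{n(R)}\to[0,1]$ of mean at most $\epsilon\delta$. This is a convex, weak$^*$ compact subset of $\ell_\infty(\Gamma)$. Applying Lemma \ref{tamesparse} to the sets $\{f_R>\epsilon\}$ shows that $\omega(f)\leq2\epsilon$ for all $f\in\mathcal{F}$.

Let $T=\sum_gu_g\otimes B_g$ be a self-adjoint finite sum with $\|T\|\leq1$. Choose $m\geq r$ so that Proposition \ref{simulate} applies to all indices greater than $m$ and so that $B_g=0$ for $|g|>\ell_{m+1}$. Because $\fB$ has infinite multiplicity, the vector states of $\ell_2(\Gamma)\otimes\cK$ form a convex, weak$^*$ dense set of states on $\fD\omin\fB$. Hence $\omega$ lies in the closure of the convex set $\mathcal{U}$ of vector states $\omega'$ satisfying
\[
|\omega'(T)-\omega(T)|<\epsilon\qquad\mbox{and}\qquad\omega'(1_{W_m})>1-\epsilon .
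\]
Vector states are weak$^*$ continuous on $\mathcal{F}$, so the minimax theorem gives
\[
\inf_{\omega'\in\mathcal{U}}\max_{f\in\mathcal{F}}\omega'(f)=\max_{f\in\mathcal{F}}\inf_{\omega'\in\mathcal{U}}\omega'(f)\leq2\epsilon .
\]
Thus there is a unit vector $\zeta$ whose state lies in $\mathcal{U}$ and is less than $3\epsilon$ on all of $\mathcal{F}$.

For each $R$ of index $n>m$ let $\zeta_R=1_{R^+}\zeta$. Let $Z_R$ be the set of $x\in X_n$ such that the part of $\zeta_R$ over $x$ has squared norm greater than $C\|\zeta_R\|^2/N_n$, and let $\xi_R$ be $\zeta_R$ with these parts removed. Then $\xi_R$ is $\|\zeta_R\|$ times a $C$-flat vector. Since $|Z_R|\leq\epsilon\delta N_n$, the indicator of the union of the sets $R^+\cap p_R^{-1}(Z_R)$ lies in $\mathcal{F}$. Therefore $\|\zeta-\sum_R\xi_R\|^2<4\epsilon$. By Lemma \ref{separate}, $\langle T\xi_R,\xi_{R'}\rangle=0$ for $R\neq R'$. Proposition \ref{simulate} now yields
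\[
\omega(T)\leq\sum_R\langle T\xi_R,\xi_R\rangle+\epsilon+4\sqrt\epsilon\leq\max_{\omega'\in\cS_{6C}}\omega'(T)+2\epsilon+4\sqrt\epsilon .
\]

The constant $C$ does not depend on $T$. By the Hahn--Banach theorem, the restriction of $\omega$ to $\fA\omin\fB$ is therefore within $2\epsilon+4\sqrt\epsilon$ in norm of the weak$^*$ compact, convex set of restrictions of elements of $\cS_{6C}$. These are extendible by Discussion \ref{SK}, and $\epsilon$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By Discussion \ref{relators}, only local reflexivity remains to be shown. Extend a given state on $\fA\omin\fB$ to $\fD\omin\fB$, and let $\pi$ and $\rho$ be the commuting representations of $\fD$ and $\fB$ on its GNS space $\cH$. It suffices to show that every vector in $\cH$ is extendible. Let $P$ and $E$ be as in Lemma \ref{injective}.

The algebra $P\pi(\fD)'$ is injective and hence semidiscrete. So the multiplication map on $P\pi(\fD)''\odot P\pi(\fD)'$ is continuous for the minimal norm (by the theorems of Connes and of Effros and Lance; see Sections 3.8 and 9.3 of \cite{BO}). As $\pi(\fA)''\subseteq\pi(\fD)''$ and $\rho(\fB)\subseteq\pi(\fD)'$, all vectors in $P\cH$ are extendible.

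By Lemma \ref{injective}(1), Lemma \ref{flatten} applies to every unit vector in $E(1-P)\cH$. The extendible vectors form a closed subspace that is invariant under each $\pi(u_g)$. By Lemma \ref{injective}(2), this subspace contains $(1-P)\cH$ as well.
\end{proof}

\section{Tensor Powers}

With the first part of Theorem \ref{main} complete, we turn to $\Gamma^3$. Throughout this section $\fN$ is a von Neumann algebra with a faithful, normal tracial state $\tau$ that contains $L(\Gamma^3)$ as a von Neumann subalgebra. Since $L(\Gamma^3)$ is a factor, $\tau$ extends its canonical trace. We write $\lambda_g$ for the group unitaries. The following construction is a twisted form of the ghost projections of Higson, Lafforgue, and Skandalis \cite{HLS}.

\begin{cons2}
\label{ghost}
Fix $n$ and write $N=N_n$. The three labellings $L_{1,1}$, $L_{2,1}$, and $L_{3,1}$ assign to each oriented edge $(x,y)$ of $X_n$ an element $s(x,y)$ of the finite set $(S\cup S^{-1})^3\subseteq\Gamma^3$. Choose a base vertex and a spanning tree of $X_n$, and let $g_x\in\Gamma^3$ be the label of the path in the tree from the base vertex to $x$.

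Since $Y_{n,i,1}$ embeds in the Cayley graph, the label of a closed path in $X_n$ is trivial in $\Gamma^3$ if and only if $c$ sums to zero along it. Hence the labels of closed paths at the base vertex form a subgroup $F_n\subseteq\Gamma^3$ that $c$ identifies with $V_n^3$. Put
\[
f(xy)=g_x\,s(x,y)\,g_y^{-1}\in F_n .
\]
This does not depend on the orientation of the edge, as $F_n$ has exponent two. Under the identification, $f$ and $c$ differ by a coboundary. So $\Delta_{\chi\circ f}$ and $\Delta_{\chi\circ c}$ are conjugate by a diagonal unitary for every character $\chi$ of $F_n$.

Let $p_\chi=|F_n|^{-1}\sum_{g\in F_n}\chi(g)\lambda_g$, which is a projection of trace $|F_n|^{-1}$. Using matrix units $e_{x,y}$ indexed by $X_n$, define elements of $\fN\otimes\mathcal{M}_N(\mathbb{C})$ by
\[
H_n^\chi=\sum_x\deg(x)\,1\otimes e_{x,x}-\sum_{(x,y)}\chi(f(xy))\,\lambda_{s(x,y)}\otimes e_{x,y}\qquad\mbox{and}\qquad U=\sum_x\lambda_{g_x}\otimes e_{x,x}.
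\]
Then
\[
UH_n^\chi U^*=\sum_{\chi'}p_{\chi'}\otimes\Delta_{(\chi\chi')\circ f}.
\]
By Lemma \ref{signs}, the spectrum of $H_n^\chi$ lies in $\{0\}\cup[\epsilon_0,2d]$, and its kernel projection is
\[
P_n^\chi=\frac1N\sum_{x,y}\lambda_{g_x}^*p_\chi\lambda_{g_y}\otimes e_{x,y}.
\]
Let $q_n^\chi=\bigvee_x\lambda_{g_x}^*p_\chi\lambda_{g_x}$. Then
\begin{equation}
\label{small}
P_n^\chi\leq q_n^\chi\otimes1\qquad\mbox{and}\qquad\tau(q_n^\chi)\leq\frac{N_n}{|V_n|^3}\leq N_n^{-1/5}.
\end{equation}
Finally, let $\operatorname{Tr}$ be the unnormalized trace and define $\omega_n^\chi=|F_n|\,(\tau\otimes\operatorname{Tr})(P_n^\chi\,\cdot\,)$. This is a state with $\omega_n^\chi(P_n^\chi)=1$.
\end{cons2}

Although each of these states has very small support, most of them resemble the trace on any given element of $\fN$.

\begin{lem2}
\label{equi}
For every separable C$^*$-subalgebra $\fC\subseteq\fN$ there are characters $\chi_n$ of $F_n$ such that $\omega_n^{\chi_n}(A\otimes1)\to\tau(A)$ for all $A\in\fC$.
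\end{lem2}
\begin{proof}
Let $\mathcal{E}_n$ be the trace-preserving conditional expectation of $\fN$ onto $L(F_n)$, and put
\[
\Theta_n(A)=\mathcal{E}_n\Bigl(\frac{1}{N_n}\sum_x\lambda_{g_x}A\lambda_{g_x}^*\Bigr)=\sum_\chi\omega_n^\chi(A\otimes1)\,p_\chi .
\]
We claim that $\|\Theta_n(A)-\tau(A)1\|_2\to0$ for all $A\in\fN$. The maps $\Theta_n$ are unital, are contractive for the $2$-norm, and vanish on elements orthogonal to $L(\Gamma^3)$. So it suffices to treat $A=\lambda_g$ with $g\neq1$.

A non-trivial element of $g_x^{-1}F_ng_x$ labels a closed path at $x$ along which some $c_i$ has non-zero sum. The lift of this path to $Y_{n,i,1}$ joins two distinct points of one fibre, and such points are at distance at least $\girth(X_n)$. By Theorem \ref{GS}, the $i$-th coordinate of the element has at least this word length. Hence $\Theta_n(\lambda_g)=0$ for large $n$, proving the claim.

The claim says that the mean of $|\omega_n^\chi(A\otimes1)-\tau(A)|^2$ over all $\chi$ tends to zero. Let $(A_j)_{j\geq1}$ be dense in the unit ball of $\fC$, and choose $\chi_n$ to minimize
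\[
\sum_j2^{-j}|\omega_n^\chi(A_j\otimes1)-\tau(A_j)|^2 .
\]
These minima tend to zero, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose $\fA$ is locally reflexive and $L(\Gamma^3)\subseteq\pi_\tau(\fA)''$. By passing to a quotient, a unitization, and a separable subalgebra, we may assume that $\fA$ is a separable, unital, weakly dense C$^*$-subalgebra of an algebra $\fN$ as above. Let $\fC$ be the C$^*$-algebra generated by $\fA$ and the unitaries $\lambda_g$, and choose $\chi_n$ by Lemma \ref{equi}.

Let $\fB=\prod_n\mathcal{M}_{N_n}(\mathbb{C})$, and view $\fN\omin\fB$ as a C$^*$-subalgebra of $\prod_n\bigl(\fN\otimes\mathcal{M}_{N_n}(\mathbb{C})\bigr)$. The elements $H_n^{\chi_n}$ involve a fixed finite set of group elements, with coefficient matrices of norm at most $d$. Hence $(H_n^{\chi_n})_{n\geq1}\in\fC\odot\fB$. By the uniform spectral gap, the projection $P=(P_n^{\chi_n})_{n\geq1}$ lies in $\fC\omin\fB$. Let $\omega$ be a weak$^*$ cluster point of the states $(T_m)_{m\geq1}\mapsto\omega_n^{\chi_n}(T_n)$ on $\fC\omin\fB$. Then
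\[
\omega(P)=1\qquad\mbox{and}\qquad\omega(A\otimes1)=\tau(A)\quad\mbox{for all }A\in\fC .
\]

For positive $B\in\fB$, the functional $\omega(\,\cdot\otimes B)$ on $\fC$ is dominated by $\|B\|\tau$, so it extends uniquely to a normal functional on $\fN$. These extensions define a functional $\widehat\omega$ on $\fN\odot\fB$. Composing $\widehat\omega$ with the normal surjection $\fA^{**}\to\fN$ gives the extension of $\omega|_{\fA\omin\fB}$ described in Discussion \ref{extendible}. That extension is continuous for the minimal norm because $\fA$ is locally reflexive. As $\fN$ is a direct summand of $\fA^{**}$, it follows that $\widehat\omega$ extends to a state on $\fN\omin\fB$. This state agrees with $\omega$ on $\fC\omin\fB$ and with $\tau$ on $\fN\otimes1$.

Let $q=\bigvee_nq_n^{\chi_n}\in\fN$. By (\ref{small}), $P\leq q\otimes1$ in $\fN\omin\fB$. Therefore
\[
1=\widehat\omega(P)\leq\tau(q)\leq\sum_{n\geq1}N_n^{-1/5}<1,
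\]
which is a contradiction.
\end{proof}

\section{Open Questions}

We close with three questions that the above arguments leave unanswered.

\medskip\noindent
{\bf Question 1)} \textit{Given $m\geq2$, is there a C$^*$-algebra whose $m$-th tensor power is locally reflexive while its next tensor power is not?}

\medskip
Corollary \ref{square} is the case $m=1$. We have not determined whether $C^*_r(\Gamma\times\Gamma)$ is locally reflexive for the group constructed here. Lemma \ref{labels} and Proposition \ref{simulate} require $|V_n|^2$ to be much smaller than $N_n$, whereas using Section 4 with two factors would require it to be much larger.

\medskip\noindent
{\bf Question 2)} \textit{Can the group in Corollary \ref{square} be torsion-free?}

\medskip
The projections of small trace in Construction \ref{ghost} come from finite subgroups, so a substitute for them would be needed.

\medskip\noindent
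{\bf Question 3)} \textit{Is there an intrinsic description of the von Neumann algebras that contain a weakly dense, locally reflexive C$^*$-subalgebra?}

\medskip
By Corollary \ref{square}, any such description must fail to be stable under tensor products.

\section{Acknowledgments and References}

Several techniques are borrowed from earlier work, in addition to those credited in the text. Placing expanders in a Cayley graph by small cancellation is due to Gromov \cite{Gr}, and finite covers of labelled graphs are used as relators in \cite{Os}. Combining concentration of measure with a net of matrix coefficients, as in Lemma \ref{labels}, is familiar from work on random operator spaces such as \cite{Pi}. Ghost phenomena were used to obstruct local reflexivity in \cite{Sa}, and the discovery that a non-exact group can have a locally reflexive reduced C$^*$-algebra belongs to \cite{ZD2}.

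\renewcommand{\refname}{}
\vspace{-2em}
\begin{thebibliography}{ACKM}

\bibitem[ACKM]{ACKM} N. Agarwal, K. Chandrasekaran, A. Kolla, and V. Madan, \textit{On the expansion of group-based lifts}, SIAM J. Discrete Math. \textbf{33} (2019).

\bibitem[AB]{AB} R. J. Archbold and C. J. K. Batty, \textit{C$^*$-tensor norms and slice maps}, J. London Math. Soc. (2) \textbf{22} (1980), 127--138.

\bibitem[BO]{BO} N. P. Brown and N. Ozawa, \textit{C$^*$-Algebras and Finite-Dimensional Approximations}, Graduate Studies in Mathematics \textbf{88}, American Mathematical Society, 2008.

\bibitem[DD]{DD} P. Dong and Z. Dong, \textit{Local reflexivity and exactness for reduced C$^*$-algebras of wreath products}, arXiv:2610.34695.

\bibitem[EH]{EH} E. G. Effros and U. Haagerup, \textit{Lifting problems and local reflexivity for C$^*$-algebras}, Duke Math. J. \textbf{52} (1985), 103--128.

\bibitem[Gr]{Gr} M. Gromov, \textit{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

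\bibitem[GS]{GS} D. Gruber and A. Sisto, \textit{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier \textbf{68} (2018); arXiv:1408.4488.

\bibitem[HLS]{HLS} N. Higson, V. Lafforgue, and G. Skandalis, \textit{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem[Ki1]{Ki1} E. Kirchberg, \textit{Exact C$^*$-algebras, tensor products, and the classification of purely infinite algebras}, Proceedings of the International Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, 1995, 943--954.

\bibitem[Ki2]{Ki2} E. Kirchberg, \textit{On subalgebras of the CAR-algebra}, J. Funct. Anal. \textbf{129} (1995), 35--63.

\bibitem[Kr]{Kr} M. Krivelevich, \textit{Finding and using expanders in locally sparse graphs}, SIAM J. Discrete Math. \textbf{32} (2018).

\bibitem[Mc]{Mc} C. McDiarmid, \textit{On the method of bounded differences}, Surveys in Combinatorics, London Math. Soc. Lecture Note Ser. \textbf{141}, 1989, 148--188.

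\bibitem[Os]{Os} D. Osajda, \textit{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem[Oz]{Oz} N. Ozawa, \textit{Weakly exact von Neumann algebras}, J. Math. Soc. Japan \textbf{59} (2007); arXiv:math/0411473.

\bibitem[PS]{PS} W. L. Paschke and N. Salinas, \textit{C$^*$-algebras associated with free products of groups}, Pacific J. Math. \textbf{82} (1979), 211--221.

\bibitem[Pi]{Pi} G. Pisier, \textit{Random matrices and subexponential operator spaces}, Israel J. Math. \textbf{203} (2014), 223--273.

\bibitem[Sa]{Sa} H. Sako, \textit{Finite-dimensional approximation properties for uniform Roe algebras}, J. London Math. Soc. (2) \textbf{102} (2020); arXiv:1212.5900.

\bibitem[Sk]{Sk} P. Skoufranis, \textit{On a notion of exactness for reduced free products of C$^*$-algebras}, J. Reine Angew. Math. \textbf{700} (2015).

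\bibitem[ZD1]{ZD1} Y. Zhao and Z. Dong, \textit{Co-amenability and local reflexivity of C$^*$-algebras}, arXiv:2611.33578.

\bibitem[ZD2]{ZD2} Y. Zhao and Z. Dong, \textit{A locally reflexive and nonexact reduced group C$^*$-algebra}, arXiv:2612.04945.

\end{thebibliography}

\end{document}
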